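# Hardness of Radio Broadcast via Conflict-Free Colorings of Hypergraphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the radio broadcast problem, a message held by one node of a known network must reach all $n$ nodes, and a node receives it only in a round in which exactly one of its neighbors transmits. The aim is a schedule with few rounds. An $O(\log^2 n)$-approximation has been known for over thirty years. The best lower bound on the ratio has been $\Omega(\log n)$, under an assumption stronger than $\mathsf P\ne\mathsf{NP}$. We close this gap. A schedule is essentially a *conflict-free collection of colorings* of a hypergraph, and we turn multi-scale sampling, which is also used to construct such collections, into a way of defeating them. We prove the following.

- It is NP-hard to distinguish networks of radius two that admit a broadcast in 3 rounds from those that need $\Omega(\log^2 n)$ rounds. The best polynomial-time approximation ratio is therefore $\Theta(\log^2 n)$, unless $\mathsf P=\mathsf{NP}$.
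- Unique Coverage and single-minded pricing have no polynomial-time $o(\log n)$-approximation unless $\mathsf P=\mathsf{NP}$. Both bounds are tight.

## I. Introduction

The radio broadcast problem was formulated by Chlamtac and Kutten [1]. A network is a graph whose nodes share one channel, so simultaneous transmissions by two neighbors of a node collide there. Given the graph and a source, we seek the shortest schedule that informs every node. Let $n$ be the number of nodes, and let the *radius* $D$ be the largest distance from the source. Chlamtac and Weinstein [2] construct schedules of length $O(D\log^2 n)$ in polynomial time. Every schedule has at least $D$ rounds, so this is an $O(\log^2 n)$-approximation. Later algorithms achieve length $D+O(\log^2 n)$ with randomization [3] and $O(D+\log^2 n)$ deterministically [4], but these do not improve the ratio for small $D$. Alon, Bar-Noy, Linial and Peleg [5] proved that some networks of radius two need $\Omega(\log^2 n)$ rounds.

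That theorem does not rule out a better approximation, since an algorithm only has to compete with the optimum of its input. Elkin and Kortsarz proved an $\Omega(\log n)$ lower bound on the ratio [6] and an $\Omega(\log^2 n)$ lower bound on the additive error [7]. Both assume $\mathsf{NP}\not\subseteq\mathsf{BPTIME}(n^{O(\log\log n)})$. These results left the optimal ratio between $\log n$ and $\log^2 n$. The one-round version of the problem, Unique Coverage, has also been studied extensively [8], [9], without a tight bound under $\mathsf P\ne\mathsf{NP}$.

Our approach has a parallel in the work of Krishnan, Mathew and Kalyanasundaram on pliable index coding [10]. They satisfy the hyperedges of a hypergraph with a collection of colorings, by sorting hyperedges into dyadic size classes and sampling vertices at the rate suited to each class. Sampling at dyadic rates also underlies the Decay protocol [11]. We assign dyadic scales to the *rounds of a schedule* instead of the hyperedges. Among $m^2$ rounds, some scale carries only about $m$ rounds. Sampling at that scale produces a receiver that hears silence or a collision in every round. Such a receiver can be described with $O(m)$ bits, so all candidates can be listed in advance. We then use Label Cover to plant two rounds that serve every receiver.

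The contributions and the plan of the paper are as follows.

- Section II states the problem and relates it to conflict-free collections (Lemmas 1 and 2).
- Section III constructs an explicit family of sets that defeats every schedule of $m^2$ rounds (Theorem 1). This derandomizes the lower bound of [5] and adds a property needed for hardness: all large rounds are made to collide.
- Section IV gives the reduction (Theorem 3) and proves the main result (Theorem 4).
- Section V treats hypergraphs of bounded overlap $\Gamma$. It shows that the $O(\log^2\Gamma)$ algorithm of [10] has the best possible approximation ratio (Theorem 5).
- Section VI derives the tight bounds for Unique Coverage and pricing.

*Notations:* We write $[n]=\{1,\dots,n\}$. The symbol $\log$ has base 2, and $\ln$ has base $e$. A hypergraph $\mathcal H=(V,\mathcal E)$ has at least one hyperedge, and all its hyperedges are nonempty. Its *overlap* is the largest number of other hyperedges that a single hyperedge meets. The standard facts about pairwise independence that we use are collected in Appendix A.

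## II. Radio Broadcast Problem

Let $G$ be a connected undirected graph with a source $s$. At the start only $s$ is informed. In each round, a set of informed nodes transmits. An uninformed node becomes informed if exactly one of its neighbors transmits. The least number of rounds needed to inform all nodes is denoted by $b(G,s)$.

**Definition 1.** A set $S\subseteq V$ *isolates* a hyperedge $E$ if $|S\cap E|=1$. Sets $S_1,\dots,S_T$ form an *isolating family* of $\mathcal H$ if each hyperedge is isolated by at least one of them. The least possible $T$ is denoted by $\tau(\mathcal H)$.

From $\mathcal H$ we form a network $G_{\mathcal H}$ of radius two. Its nodes are a source $s$, the vertices in $V$, and one *receiver* for each hyperedge. The source is adjacent to all of $V$, and each receiver is adjacent to the vertices of its hyperedge.

**Lemma 1.** $b(G_{\mathcal H},s)=\tau(\mathcal H)+1$.

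*Proof.* A transmission by $s$ informs all of $V$, and the sets of an isolating family then inform all receivers. Conversely, no vertex of $V$ can transmit in the first round. The neighbors of a receiver are exactly the vertices of its hyperedge. Hence the subsets of $V$ that transmit in the remaining rounds form an isolating family. ∎

**Example 1.** Let $\mathcal E=\{\{1,2\},\{2,3\},\{1,3\}\}$. The sets $\{1\}$ and $\{2\}$ form an isolating family. One set cannot suffice, because a triangle is not bipartite. Thus $b(G_{\mathcal H},s)=3$.

Following [10], a *conflict-free collection* consists of colorings $C^p:V\to[L_p]$ such that every hyperedge contains some color exactly once under some $C^p$. The *conflict-free covering number* $\alpha_{CF}(\mathcal H)$ is the minimum of $\sum_pL_p$ over these collections.

**Lemma 2.** $\tau(\mathcal H)\le\alpha_{CF}(\mathcal H)\le2\tau(\mathcal H)$.

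*Proof.* The color classes of a conflict-free collection form an isolating family. Conversely, each set of an isolating family, together with its complement, defines a 2-coloring. ∎

## III. Explicit Sets that Defeat Short Schedules

Throughout this section, $m\ge32$ is an integer and $\mathbb F$ is the field with $2^{6m}$ elements.

**Definition 2.** A set $Z\subseteq\mathbb F$ *blocks* the sets $S_1,\dots,S_T\subseteq\mathbb F$ if

1. $|Z\cap S_t|\ne1$ for every $t$, and
2. $|Z\cap S_t|\ge2$ for every $t$ with $|S_t|\ge2^{2m}$.

We first choose a scale in Subsection III-A. We then sample at that scale in Subsection III-B.

### A. Choosing a scale

The next lemma discards a small set $U$, so that each $S_t$ either disappears or remains fairly large. Removing small sets and then averaging over scales is modeled on the argument of [5].

**Lemma 3.** Let $S_1,\dots,S_T\subseteq\mathbb F$ with $T\le m^2$. There exist $i\in[m]$ and $U\subseteq\mathbb F$ with $|U|\le3m2^i$ such that every $S_t\not\subseteq U$ satisfies $|S_t\setminus U|\ge2$, and
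$$\sum_{t:\,S_t\not\subseteq U}\frac1{|S_t\setminus U|}\le\frac{6m}{2^i}.\tag{1}$$

*Proof.* We grow a set $W$, initially empty, in stages $j=1,2,\dots$. In stage $j$, as long as some unprocessed index $t$ has $|S_t\setminus W|\le2^j$, we add $S_t$ to $W$, mark $t$ as processed, and put $\ell(t)=j$. Every index is eventually processed. Let $U_j$ be the value of $W$ at the end of stage $j$.

For each $t$ we have $\sum_{i\in[m]}2^{-|i-\ell(t)|}\le3$. Hence some $i\in[m]$ satisfies
$$\sum_t2^{-|i-\ell(t)|}\le\frac{3T}{m}\le3m.\tag{2}$$
Put $U=U_i$. Processing $t$ adds at most $2^{\ell(t)}$ elements, so (2) gives
$$|U|\le\sum_{t:\,\ell(t)\le i}2^{\ell(t)}\le3m2^i.$$

Suppose $S_t\not\subseteq U$. Then $\ell(t)>i$. The index $t$ was still unprocessed at the end of stage $\ell(t)-1$, and $U\subseteq U_{\ell(t)-1}$. Therefore
$$|S_t\setminus U|>2^{\ell(t)-1}\ge2.$$
The left side of (1) is thus at most $2^{1-i}\sum_{t:\,\ell(t)>i}2^{i-\ell(t)}$, which is at most $6m/2^i$ by (2). ∎

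### B. Sampling with a short description

For each $r\in[6m]$, fix a set $K_r\subseteq\mathbb F$ of size $2^{-r}|\mathbb F|$. For $\omega=(\kappa,\kappa')\in\mathbb F^2$, define the *sample*
$$P_r(\omega)=\{x\in\mathbb F:\ \kappa x+\kappa'\in K_r\}.$$
If $\omega$ is uniform, the events $x\in P_r(\omega)$ are pairwise independent, and each has probability $2^{-r}$.

Our sets will be unions of samples taken from a pairwise independent sequence, as in two-point sampling [12]. To keep their number small, we restrict which terms of the sequence may be used. Put $g=42m$.

**Definition 3.** A set $J\subseteq[2^mg]$ is *sparse* if, for each integer $0\le k<m$, it has at most $4g(3/4)^k$ elements in the interval $(2^kg,\,2^{k+1}g]$.

The following count is proved in Appendix B.

**Claim 1.** There are at most $e^{70g}$ sparse sets, and they can be listed in time $2^{O(m)}$.

Fix distinct elements $z_1,\dots,z_{2^mg}$ of $\mathbb F$. Let $\mathcal Z_m$ be the family of all sets
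$$\bigcup_{j\in J}P_r(\omega+z_j\omega'),\qquad r\in[6m],\quad\omega,\omega'\in\mathbb F^2,\quad J\text{ sparse}.$$

**Theorem 1.** The family $\mathcal Z_m$ has size $2^{O(m)}$ and can be constructed deterministically in time $2^{O(m)}$. Any $T\le m^2$ subsets of $\mathbb F$ are blocked by some member of $\mathcal Z_m$.

*Proof.* The bounds on size and time follow from Claim 1. A representation of $\mathbb F$ can be found by exhaustive search within the same time.

Given $S_1,\dots,S_T$, take $i$ and $U$ from Lemma 3. For each $S_t\not\subseteq U$, split $S_t\setminus U$ into two disjoint *parts*, each of size at least $|S_t\setminus U|/3$. There are at most $2m^2$ parts, and (1) gives
$$\sum_A\frac1{|A|}\le\frac{36m}{2^i},\tag{3}$$
where $A$ runs over the parts.

It suffices to find $Z\in\mathcal Z_m$ that avoids $U$ and meets every part. Such a $Z$ misses every $S_t\subseteq U$ and meets every other $S_t$ at least twice. Moreover, $|U|\le3m2^m<2^{2m}$, so no set of size at least $2^{2m}$ lies in $U$.

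Choose $r$ with $12m2^i\le2^r<24m2^i$, and put $p=2^{-r}$. Then $r\in[6m]$ and $p|U|\le1/4$. Call a sample *useful* for a part $A$ if it meets $A$ and avoids $U$. Let $\gamma_A$ be the probability that $P_r(\omega)$ is useful for $A$ when $\omega$ is uniform.

To bound $\gamma_A$, take $A'\subseteq A$ of size $\min(|A|,2^{r-2})$. For $x\in A'$, pairwise independence gives
$$\Pr\big[P_r(\omega)\cap(A'\cup U)=\{x\}\big]\ge p\,(1-p|A'|-p|U|)\ge p/2.$$
These events are disjoint for different $x$, so $\gamma_A\ge\min(p|A|/2,\,1/8)$. With (3), this yields
$$\sum_A\frac1{\gamma_A}\le\sum_A\Big(\frac{2^{r+1}}{|A|}+8\Big)\le(48\cdot36+16)m^2\le g^2.\tag{4}$$

Now choose $\omega,\omega'\in\mathbb F^2$ independently and uniformly. The points $\omega+z_j\omega'$ are uniform and pairwise independent. Let $j_A$ be the least $j$ for which $P_r(\omega+z_j\omega')$ is useful for $A$, with $j_A=\infty$ if there is none. By Lemma 6, $\Pr[j_A>j]\le1/(j\gamma_A)$ for $j\le2^mg$.

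For $0\le k\le m$, let $N_k$ be the number of parts with $j_A>2^kg$. By (4), $\mathbb E[N_k]\le g2^{-k}$. Markov's inequality gives
$$\Pr\big[N_k>4g(3/4)^k\big]\le\tfrac14(2/3)^k.$$
These probabilities sum to at most $3/4$. We can therefore fix $\omega,\omega'$ such that $N_k\le4g(3/4)^k$ for all $0\le k\le m$.

Since $m\ge32$, we have $4g(3/4)^m<1$. So $N_m=0$, and every $j_A$ is finite. The set $J$ of all the values $j_A$ is then sparse. The corresponding member of $\mathcal Z_m$ is a union of useful samples, at least one for each part. It avoids $U$ and meets every part. ∎

**Remark 1.** Take the nonempty members of $\mathcal Z_m$ as hyperedges. Any $m^2-1$ sets, together with $\mathbb F$ itself, are blocked by some member, and that member is nonempty. This hypergraph therefore has $\tau\ge m^2$. By Lemma 1, we obtain explicit networks of radius two that need $\Omega(\log^2n)$ rounds.

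## IV. Hardness of Approximating the Broadcast Time

A *Label Cover* instance $\Phi$ is a bipartite multigraph with sides $L,R$ and no isolated nodes, together with alphabets $\Sigma_L,\Sigma_R$. Each edge $e$, with ends $u_e\in L$ and $w_e\in R$, carries a map $\pi_e:\Sigma_L\to\Sigma_R$. A labeling $f$ satisfies $e$ if $\pi_e(f(u_e))=f(w_e)$. The largest fraction of edges satisfied by a labeling is $\operatorname{val}(\Phi)$. We use two published hardness results.

**Theorem 2.**

(a) (Dinur and Steurer [13], building on Moshkovitz and Raz [14].) For every constant $c>0$, given an instance with at most $N$ edges and alphabets of size at most $N$, it is NP-hard to distinguish $\operatorname{val}(\Phi)=1$ from $\operatorname{val}(\Phi)\le(\log N)^{-c}$.

(b) (The PCP theorem with parallel repetition [15]; see [16].) There is a constant $c_0$ such that, for every fixed $0<\varepsilon\le1/2$, it is NP-hard to distinguish $\operatorname{val}(\Phi)=1$ from $\operatorname{val}(\Phi)\le\varepsilon$ on instances whose degrees and alphabet sizes are at most $\varepsilon^{-c_0}$.

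### A. The hypergraph of a Label Cover instance

Let $m\ge32$, and let $\Phi$ have all degrees and both alphabet sizes at most $2^m$. Put $q=2^{3m}$. The vertex set of the hypergraph $\mathcal H_\Phi$ is
$$V=L\times[q]\times\Sigma_L\times\{0,1\}.$$
For $u\in L$ and $y\in[q]$, the *cell* $B(u,y)$ consists of all vertices $(u,y,\sigma,\xi)$.

For $w\in R$, let $V_w$ be the union of the cells $B(u,y)$ with $u$ adjacent to $w$. We have $|V_w|\le2^{5m+1}$. For each $w$, fix an injection of $V_w$ into $\mathbb F$ and use it to regard $V_w$ as a subset of $\mathbb F$.

Regard $\Sigma_R$ as a subset of $\mathbb F_2^m$, and let $\mathcal A$ be the set of the $2^{m+1}$ affine maps $\mathbb F_2^m\to\mathbb F_2$. For $w\in R$ and $a\in\mathcal A$, define
$$X_{w,a}=\{(u,y,\sigma,\xi)\in V_w:\ a(\pi_e(\sigma))\ne\xi\text{ for some edge }e\text{ joining }u\text{ and }w\}.$$
For every $w\in R$, every neighbor $u_0$ of $w$, every $y_0\in[q]$, every $a\in\mathcal A$ and every $Z\in\mathcal Z_m$, include the hyperedge
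$$E=B(u_0,y_0)\ \cup\ (Z\cap X_{w,a}).\tag{5}$$

The cell in (5) supplies the single transmission that a good schedule uses. The second term supplies interference. A satisfying labeling avoids all of this interference for one of the two values of $\xi$.

This use of a bit and its complement comes from the Set Cover reduction of Lund and Yannakakis [17]. The idea of combining a two-prover system with the networks of [5] is due to Elkin and Kortsarz [6], [7].

**Theorem 3.** There is an absolute constant $C$ with the following property. If $\Phi$ has at most $N$ edges, then $\mathcal H_\Phi$ has $|V|+|\mathcal E|<N2^{Cm}$ and overlap at most $2^{Cm}$. It can be constructed deterministically in time polynomial in $N$ and $2^m$. Moreover:

1. if $\operatorname{val}(\Phi)=1$, then $\tau(\mathcal H_\Phi)\le2$;
2. if $\operatorname{val}(\Phi)\le m^{-7}$, then $\tau(\mathcal H_\Phi)>m^2$.

*Proof.* Each $w$ contributes $2^{O(m)}$ hyperedges, all contained in $V_w$. Each vertex lies in at most $2^m$ of the sets $V_w$. Together with Theorem 1, this gives the bounds on size, overlap and time.

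*Part 1.* Let $f$ satisfy every edge. For $\xi\in\{0,1\}$, put
$$S_\xi=\{(u,y,f(u),\xi):u\in L,\ y\in[q]\}.$$
Consider a hyperedge (5), and take $\xi=a(f(w))$. Every edge $e$ at $w$ satisfies $a(\pi_e(f(u_e)))=\xi$. So $S_\xi$ is disjoint from $X_{w,a}$. It contains exactly one vertex of $B(u_0,y_0)$, and hence isolates $E$.

*Part 2.* Put $T=m^2$ and $\varepsilon=m^{-7}$. Let $S_1,\dots,S_T\subseteq V$ be arbitrary, possibly empty. We find a hyperedge that none of them isolates, by choosing in turn $w$, $a$, $(u_0,y_0)$ and $Z$.

Whenever $S_t$ meets a cell $B(u,y)$, fix one vertex of the intersection as its *representative*, and write it as $(u,y,\sigma_t(u,y),\xi_t(u,y))$. For $w\in R$, let $\Pi_w$ be the set of pairs $(e,y)$, where $e$ is an edge at $w$ and $y\in[q]$. Say that $S_t$ *touches* $(e,y)$ if it meets $B(u_e,y)$. For $\beta\in\Sigma_R$, let $\mu_{w,t}(\beta)$ be the fraction of pairs $(e,y)\in\Pi_w$ that are touched by $S_t$ and satisfy $\pi_e(\sigma_t(u_e,y))=\beta$.

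*Choice of $w$.* Label each $u\in L$ by choosing $(t,y)\in[T]\times[q]$ uniformly and using $\sigma_t(u,y)$. If that label is undefined, use an arbitrary one. Label each $w\in R$ by a value $\beta$ that maximizes $\sum_t\mu_{w,t}(\beta)$. The expected fraction of satisfied edges at $w$ is at least
$$\frac1T\max_\beta\sum_t\mu_{w,t}(\beta).$$
Since $\operatorname{val}(\Phi)\le\varepsilon$, this quantity is at most $\varepsilon$ for some $w$. Fix such a $w$, and write $\mu_t$ for $\mu_{w,t}$. Then
$$\mu_t(\beta)\le T\varepsilon\qquad\text{for all }t\text{ and }\beta.\tag{6}$$
Let $\nu_t=\sum_\beta\mu_t(\beta)$, which is the fraction of $\Pi_w$ touched by $S_t$. Call $t$ *heavy* if $\nu_t\ge1/T$, and *light* otherwise.

*Choice of $a$.* Take $a\in\mathcal A$ uniformly. Let $Y_t$ be the fraction of pairs $(e,y)\in\Pi_w$ that are touched by $S_t$ and satisfy
$$a\big(\pi_e(\sigma_t(u_e,y))\big)\ne\xi_t(u_e,y).$$
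Group these pairs by $\beta=\pi_e(\sigma_t(u_e,y))$. The contribution of $\beta$ to $Y_t$ depends only on the uniform bit $a(\beta)$. It has mean $\mu_t(\beta)/2$ and variance at most $\mu_t(\beta)^2/4$. The bits $a(\beta)$ are pairwise independent, so (6) gives
$$\mathbb E[Y_t]=\frac{\nu_t}2,\qquad\operatorname{Var}(Y_t)\le\frac{T\varepsilon\nu_t}4.$$
For heavy $t$, Chebyshev's inequality yields
$$\Pr[Y_t<\nu_t/4]\le\frac{4T\varepsilon}{\nu_t}\le4T^2\varepsilon.$$
Since $4T^3\varepsilon=4/m<1$, we can fix $a$ such that $Y_t\ge1/(4T)$ for every heavy $t$.

Let $d$ be the degree of $w$. For heavy $t$, at least $dq/(4T)$ pairs are counted by $Y_t$. The representative of each such pair lies in $S_t\cap X_{w,a}$, and a representative accounts for at most $d$ pairs. Hence
$$|S_t\cap X_{w,a}|\ge\frac q{4T}\ge2^{2m}\qquad\text{for every heavy }t.\tag{7}$$

*Choice of $(u_0,y_0)$.* There are at most $T$ light sets, and each touches less than a $1/T$ fraction of $\Pi_w$. So some pair $(e_0,y_0)\in\Pi_w$ is touched by none of them. With $u_0=u_{e_0}$, we have
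$$S_t\cap B(u_0,y_0)=\emptyset\qquad\text{for every light }t.\tag{8}$$

*Choice of $Z$.* By Theorem 1, some $Z\in\mathcal Z_m$ blocks the sets $S_t\cap X_{w,a}$, $t\in[T]$.

Let $E$ be the hyperedge (5) given by these choices. If $t$ is heavy, then (7) and the second condition of Definition 2 give $|S_t\cap E|\ge2$. If $t$ is light, then (8) and the first condition give
$$|S_t\cap E|=|S_t\cap X_{w,a}\cap Z|\ne1.$$
No $S_t$ isolates $E$, so $\tau(\mathcal H_\Phi)>T$. ∎

### B. The approximation threshold

We can now prove the main result.

**Theorem 4.** There is a constant $c>0$ such that, for $n$-node networks of radius two, it is NP-hard to distinguish
$$b(G,s)\le3\qquad\text{from}\qquad b(G,s)\ge c\log^2n.$$

*Proof.* Take an instance from Theorem 2(a) with exponent 8. We may assume that $N$ is large. Put $m=\lceil\log N\rceil$. Then $m\ge32$, all degrees and alphabet sizes are at most $2^m$, and $(\log N)^{-8}\le m^{-7}$.

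By Theorem 3, the network of $\mathcal H_\Phi$ can be built in polynomial time and has $n\le2^{(C+1)m}$ nodes. By Lemma 1, its broadcast time is at most 3 when $\operatorname{val}(\Phi)=1$. In the other case it exceeds $m^2\ge(\log^2n)/(C+1)^2$. ∎

Combining Theorem 4 with the algorithm of [2] gives the threshold.

**Corollary 1.** Unless $\mathsf P=\mathsf{NP}$, the best approximation ratio achievable in polynomial time for radio broadcast is $\Theta(\log^2n)$.

#### Comparison with known hardness results

The strongest earlier bounds that we know of are those of Elkin and Kortsarz. Theorem 4 raises the multiplicative bound of [6] from $\Omega(\log n)$ to $\Omega(\log^2n)$. It also implies the additive bound of [7], now on instances whose optimum is at most 3. In both cases, the hypothesis about randomized quasi-polynomial time is replaced by $\mathsf P\ne\mathsf{NP}$.

**Remark 2.** For $2\le D\le m^2$, join a new source to $s$ by a path with $D-2$ edges. The resulting network has radius $D$ and broadcast time $\tau(\mathcal H_\Phi)+D-1$. The two cases now have broadcast times at most $D+1$ and at least $D+m^2$. Thus the ratio $O(1+(\log^2n)/D)$ that follows from [4] is optimal in this range.

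## V. The Bounded Overlap Case

For a hypergraph of overlap at most $\Gamma$, the algorithm of [10] finds a conflict-free collection with $O(\log^2\Gamma)$ colors in polynomial time. We show that this cannot be improved even when four colors are known to suffice.

**Theorem 5.** There is a constant $c>0$ such that, for every sufficiently large fixed $\Gamma$, it is NP-hard to distinguish $\alpha_{CF}(\mathcal H)\le4$ from $\alpha_{CF}(\mathcal H)\ge c\log^2\Gamma$ for hypergraphs of overlap at most $\Gamma$.

*Proof.* Put $m=\lfloor(\log\Gamma)/C\rfloor$ and use Theorem 2(b) with $\varepsilon=m^{-7}$. For large $\Gamma$, we have $m\ge32$, and the degrees and alphabet sizes are at most $m^{7c_0}\le2^m$. By Theorem 3, $\mathcal H_\Phi$ has overlap at most $\Gamma$. By Lemma 2, its covering number is at most 4 in the first case and exceeds $m^2$ in the second. ∎

## VI. Extension to Unique Coverage and Pricing

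In *Unique Coverage*, we are given a hypergraph with $n$ hyperedges and seek one set that isolates as many of them as possible. Demaine, Feige, Hajiaghayi and Salavatipour [8] gave an $O(\log n)$-approximation. They also proved a matching lower bound under a hypothesis on bipartite independent sets. Guruswami and Lee [9] proved hardness within $\log^{1-\epsilon}n$, assuming that NP has no quasi-polynomial algorithms.

**Corollary 2.** There is a constant $\delta>0$ such that Unique Coverage has no polynomial-time approximation with ratio $\max(1,\delta\log n)$, unless $\mathsf P=\mathsf{NP}$.

*Proof.* Suppose such an algorithm exists. Consider a hypergraph from the proof of Theorem 4, with $n\le2^{(C+1)m}$ hyperedges, and put $\rho=\max(1,\delta\log n)$. Run the algorithm, delete the hyperedges that it isolates, and repeat, for at most $m^2$ iterations.

If $\tau\le2$, some set always isolates at least half of the remaining hyperedges. Each iteration then removes at least a $1/(2\rho)$ fraction of them. None remain after $\lfloor2\rho\ln n\rfloor+1$ iterations, which is at most $m^2$ for $\delta=1/(4(C+1)^2)$ and large $m$. If $\tau>m^2$, some hyperedge must remain. So the procedure distinguishes the two cases. ∎

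In *single-minded pricing* with unlimited supply, the vertices are items and the $n$ hyperedges are bundles wanted by buyers. The seller sets prices $x_v\ge0$. A buyer pays $x(E)=\sum_{v\in E}x_v$ if this is within the buyer's budget, and otherwise pays nothing. The goal is maximum revenue. An $O(\log n+\log|V|)$-approximation is known [18]. Hardness within $\log^{1-\epsilon}(n+|V|)$ was proved in [19] under a quasi-polynomial assumption. The connection to Unique Coverage is from [8], and we include the short rounding argument.

**Lemma 4.** Given nonnegative rationals $(x_v)_{v\in V}$, one can find in polynomial time a set that isolates at least $\frac14\sum_{E:\,x(E)\le1}x(E)$ hyperedges.

*Proof.* Select each $v$ with $x_v\le1$ independently with probability $x_v/2$, and select no other vertex. A hyperedge with $x(E)\le1$ is isolated with probability at least
$$\sum_{v\in E}\frac{x_v}2\Big(1-\frac{x(E)}2\Big)\ge\frac{x(E)}4.$$
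The method of conditional expectations makes the selection deterministic. ∎

**Corollary 3.** Unless $\mathsf P=\mathsf{NP}$, single-minded pricing has no polynomial-time $o(\log(n+|V|))$-approximation, even when all budgets equal 1.

*Proof.* Give price 1 to the vertices of a set $S$ and price 0 to all others. The revenue is the number of hyperedges isolated by $S$. By Lemma 4, a ratio $\rho$ for pricing therefore gives a ratio $4\rho$ for Unique Coverage. All instances in the proof of Corollary 2 have $n+|V|\le2^{(C+1)m}$, so that proof applies. ∎

**Remark 3.** The number 3 in Theorem 4 cannot be lowered to 2, unless $\mathsf P=\mathsf{NP}$. If two rounds suffice in a network of radius two, then one set of neighbors of the source isolates all the other neighborhoods that must be reached. For the corresponding hypergraph, the linear system $x\ge0$, $x(E)=1$ for all $E$, is feasible. This relaxation was used by Guruswami and Trevisan [20]. Repeated use of Lemma 4 then gives a schedule with $O(\log n)$ rounds in polynomial time.

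## VII. Discussion

We have determined the approximability of radio broadcast up to a constant factor, assuming only $\mathsf P\ne\mathsf{NP}$. The same reduction gives tight bounds for the conflict-free covering number, Unique Coverage and single-minded pricing. Our constants are far from optimized, and the leading constant of each threshold remains open. It would also be interesting to know whether the $\log^2n$ threshold holds for conflict-free coloring of closed neighborhoods, or for the length of linear pliable index codes. Our argument does not cover these problems, since a receiver can use its own color in the first and can combine several transmissions in the second.

## Appendix A. Tools from Probability

**Lemma 5.** Let $\omega,\omega'$ be independent uniform elements of $\mathbb F^d$. The vectors $\omega+z\omega'$, for $z\in\mathbb F$, are uniform and pairwise independent. Likewise, the values of a uniformly random affine map $\mathbb F_2^m\to\mathbb F_2$ are uniform and pairwise independent.

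*Proof.* In each case, the values at two distinct points form a surjective linear function of the random coefficients. ∎

**Lemma 6.** If $Y$ is a sum of pairwise independent random variables, then its variance is the sum of their variances, and
$$\Pr\big[|Y-\mathbb EY|\ge\lambda\big]\le\frac{\operatorname{Var}(Y)}{\lambda^2}\qquad(\lambda>0).$$
In particular, among $j$ pairwise independent events of probability $\gamma>0$, the probability that none occurs is at most $1/(j\gamma)$.

*Proof.* The first statement is Chebyshev's inequality with vanishing covariances. For the second, the number of events that occur has mean $j\gamma$ and variance at most $j\gamma$. ∎

## Appendix B. Proof of Claim 1

There are $2^g$ choices for $J\cap[g]$. Fix $0\le k<m$, and put $h=4g(3/4)^k$ and $\theta=4^{-k}$. The interval $(2^kg,\,2^{k+1}g]$ contains $2^kg$ integers. The sum of $\theta^{|I|}$ over all its subsets $I$ is $(1+\theta)^{2^kg}$. Each subset with $|I|\le h$ contributes at least $\theta^h$ to this sum. The number of these subsets is therefore at most
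$$\theta^{-h}(1+\theta)^{2^kg}\le\exp\big(4gk(3/4)^k\ln4+g2^{-k}\big).$$
We have $\sum_{k\ge0}k(3/4)^k=12$ and $\sum_{k\ge0}2^{-k}=2$. Multiplying over the intervals, the number of sparse sets is at most
$$\exp\big((\ln2+48\ln4+2)g\big)\le e^{70g}.$$
To list them, enumerate the permitted subsets of each interval and take all combinations. This takes time $2^{O(m)}$. ∎
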